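\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,linesnumbered,noend]{algorithm2e}

\newtheorem{theorem}{Theorem}
\newtheorem{property}{Property}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\bx}{\bar x}
\newcommand{\by}{\bar y}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\poly}{poly}

\title{Relative Nash Equilibria for Nonnegative Games:\\ Small Supports and a Two-Thirds Guarantee}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study multiplicative approximations of Nash equilibria in two-player games with nonnegative payoffs. We first show that, for every fixed $\varepsilon>0$, such a game has a $(1-\varepsilon)$-relative equilibrium with logarithmic supports, which can be found in quasi-polynomial time. This answers a question of Babichenko, Papadimitriou and Rubinstein. We then give, for every fixed $\delta>0$, a deterministic polynomial time algorithm that secures to each player a fraction $\frac23-\delta$ of her best response payoff, improving the ratio $\frac12$ of Feder, Nazerzadeh and Saberi. The algorithm is a variant of Fictitious Play in which each player has her own clock, and its analysis uses a modified exploitability as a Lyapunov function. It applies to all nonnegative bilinear games, including two-player extensive form games with perfect recall.
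\end{abstract}

\section{Introduction}

Computing a Nash equilibrium is PPAD-complete, even with two players~\cite{DGP,CDT}, and this has led to a long study of approximate equilibria. For additive errors and payoffs in $[0,1]$, any constant error can be reached in quasi-polynomial time~\cite{LMM}. This is essentially optimal under the exponential time hypothesis for PPAD~\cite{Rub16}, and polynomial time algorithms now reach an error of about $0.31$~\cite{LiLi}. However, an additive guarantee says nothing when the payoffs at stake are much smaller than the largest payoff of the game. A \emph{relative} equilibrium avoids this defect: it gives each player a prescribed fraction of what she could obtain by deviating.

Relative equilibria are less well understood. Finding a well-supported one is PPAD-complete for a constant error, for signed payoffs~\cite{Das} and also for positive payoffs~\cite{Rub18}. Babichenko, Papadimitriou and Rubinstein~\cite[Section~4]{BPR} removed the well-supported requirement, under a PCP-type conjecture, in games that have negative payoffs. They left open whether hardness persists when both players have positive payoffs, and whether any such game forces super-logarithmic supports. On the algorithmic side, the best published polynomial time ratio that we know of is the $\frac12$ obtained in 2007 by Feder, Nazerzadeh and Saberi~\cite{FNS}.

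We address both questions by reserving part of each strategy for an \emph{anchor}, a profile that need not be stable but pays both players well. For the polynomial time result, the remaining mass is added in small increments, each chosen by a linear program. The anchor gives an initial credit, and the increments either spend no more than this credit or reveal a better anchor. We obtain three results: (1) logarithmic supports and a quasi-polynomial algorithm exist for every constant relative error, so the support question of~\cite{BPR} has a negative answer, and so does the hardness question unless PPAD has quasi-polynomial algorithms; (2) the ratio $\frac23-\delta$ is achievable in polynomial time in bimatrix games; and (3) the same ratio is achievable when the strategy sets are arbitrary polytopes.

\section{Background on Nonnegative Two-Player Games}

A \emph{bilinear game}~\cite{GJM} consists of two nonempty rational polytopes $\X\subset\mathbb R^m$ and $\Y\subset\mathbb R^n$, given by linear inequalities, and two rational matrices $R$ and $C$. At the profile $(x,y)\in\X\times\Y$, the players receive $xRy$ and $xCy$, where we omit transposes. The game is \emph{nonnegative} if both payoffs are nonnegative on $\X\times\Y$. We write $L$ for its encoding length. Bimatrix games are the case where $\X$ and $\Y$ are simplices. Two-player extensive form games with perfect recall are bilinear games through the sequence form~\cite{KMS}.

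\medskip\noindent\textbf{Relative equilibrium:} The best response payoffs are $h_1(y)=\max_{x\in\X}xRy$ and $h_2(x)=\max_{y\in\Y}xCy$. For $\theta\in[0,1]$, a profile is a \emph{$\theta$-relative equilibrium} if
\[
xRy\ge\theta\,h_1(y)\qquad\text{and}\qquad xCy\ge\theta\,h_2(x).
\]
The notion is unchanged when $R$ and $C$ are multiplied by two positive constants. For payoffs in $[0,1]$, it implies an additive error of at most $1-\theta$.

\medskip\noindent\textbf{Exploitability:} We fix $\rho=\frac23$ and measure the distance to a $\rho$-relative equilibrium by
\[
\phi_1(x,y)=\rho\,h_1(y)-xRy,\qquad \phi_2(x,y)=\rho\,h_2(x)-xCy .
\]

\noindent\textbf{Partial strategies:} After appending a coordinate, we may assume that the first coordinate equals $1$ on $\X$ and on $\Y$. We call the first coordinate $\mu(w)$ of a vector $w$ its \emph{mass}. A \emph{partial strategy} of the first player is an element $\alpha x$ of $\cone\X$, with $x\in\X$ and mass $\alpha\ge0$, and likewise for the second player. The formulas for $h_i$ and $\phi_i$ make sense for partial strategies.

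\medskip\noindent\textbf{Standard tools:} We use the theorems of Nash and Brouwer, and the minimax theorem for bi-affine functions on polytopes. We also use that the following tasks take polynomial time~\cite[Chapter~6]{GLS}: solving linear programs, finding vertices that span the affine hull of a polytope, and writing a point of a polytope in $\mathbb R^m$ as a convex combination of at most $m+1$ vertices.

\section{Small Supports in Bimatrix Games}

Sampling from an exact equilibrium~\cite{LMM} gives no relative guarantee when the equilibrium payoffs are tiny. We therefore sample from a different profile. Each player is forced to put a small probability on an action against which her opponent can collect his largest payoff, and the rest of the mass is put in equilibrium. By nonnegativity, the forced mass costs only a small fraction of the payoff. It also keeps both best response payoffs away from zero, which is what sampling requires.

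\begin{theorem}\label{thm:support}
Let $\varepsilon\in(0,1)$. Every $m\times n$ bimatrix game with nonnegative payoffs has a $(1-\varepsilon)$-relative equilibrium in which each strategy is uniform on a multiset of
\[
T=\left\lceil 256\,\varepsilon^{-3}\ln(m+n+5)\right\rceil
\]
actions. Hence such an equilibrium can be computed in time $(mn)^{T}\poly(L,1/\varepsilon)$.
\end{theorem}

The proof is short and is given in Appendix~\ref{app:support}. As relative guarantees imply additive ones, known lower bounds apply. Logarithmic supports are necessary for $\varepsilon<\frac12$~\cite{FNS}. Under the exponential time hypothesis for PPAD, $n\times n$ games require time $n^{\log^{1-o(1)}n}$ for some constant $\varepsilon$~\cite{Rub16}. There is no conflict with the hardness result of~\cite{Rub18}, because the forced actions need not be good responses.

\section{Fictitious Play with Two Clocks}\label{sec:process}

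We now turn to polynomial time, for general nonnegative bilinear games. Fix an integer $N\ge3$ and set
\[
\tau=\rho/N,\qquad \kappa=1+1/N,\qquad M=32 .
\]

\noindent\textbf{Anchor:} An anchor is a profile $(x^\circ,y^\circ)$ at which both payoffs are positive. We always rescale $R$ and $C$ so that $x^\circ Ry^\circ=x^\circ Cy^\circ=1$. A profile $(x,y)$ is \emph{improving} if
\[
(xRy)(xCy)>\kappa^2\qquad\text{or}\qquad \max\{xRy,\,xCy\}>M .
\]
From an improving profile we can build an anchor with a larger product of payoffs, and we then restart. A partial strategy $\alpha x$ is \emph{tame} if $(\alpha x)Ry\le\alpha M$ and $(\alpha x)Cy\le\alpha M$ for all $y\in\Y$, and likewise for the second player. Linear programming either certifies tameness or returns an improving profile.

\medskip\noindent\textbf{State and clocks:} The state is a pair $z=(\bx,\by)$ of partial strategies. Its \emph{clocks} are the masses that remain to be placed:
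\[
a=\max\{1-\mu(\bx),0\},\qquad b=\max\{1-\mu(\by),0\}.
\]
We start from $z_0=(1-\rho)(x^\circ,y^\circ)$, so that $a=b=\rho$. For $k=0,\dots,2N-1$, we set $z_{k+1}=z_k+\tau\zeta_k$, where the increment $\zeta_k$ belongs to the polytope
\[
Z=\{(u,v)\in\cone\X\times\cone\Y:\ \mu(u)+\mu(v)=1\}.
\]
For $\zeta=(u,v)$ we write $\alpha=\mu(u)$ and $\beta=\mu(v)$. The two masses of $z_{2N}$ add up to $2$, but they need not both equal $1$.

\medskip\noindent\textbf{Lyapunov function:} Given a weight $\lambda\in[0,1]$ and a pair of deviations $(x,y)\in\X\times\Y$, let
\begin{align*}
D(z;x,y)={}&\lambda\big[(\rho-a)\,xR\by-b\,\bx Ry-\bx R\by\big]\\
&+(1-\lambda)\big[(\rho-b)\,\bx Cy-a\,xC\by-\bx C\by\big].
\end{align*}
The first bracket compares $\rho\,xR\by$ with the payoff of the completed profile $(\bx+ax,\by+by)$, leaving out the term $ab\,xRy$. When $a=b=0$, the maximum of $D$ over $(x,y)$ is $\lambda\phi_1+(1-\lambda)\phi_2$. Given two \emph{forecasts} $F,G\in[0,M]$, we add to $D$ the reserve
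\[
W(z)=F\,b(\rho-a)+G\,a(\rho-b).
\]
With $A=\lambda R+(1-\lambda)C$, the derivative of $D+W$ in the direction $\zeta=(u,v)$ is the \emph{drift}
\begin{equation}\label{eq:drift}
\begin{aligned}
\Gamma(\zeta;x,y)={}&(\alpha x-u)A\by+\bx A(\beta y-v)\\
&+\lambda\big[(\rho-a)\,xRv-b\,uRy\big]+(1-\lambda)\big[(\rho-b)\,uCy-a\,xCv\big]\\
&+F\big[\alpha b-\beta(\rho-a)\big]+G\big[\beta a-\alpha(\rho-b)\big].
\end{aligned}
\end{equation}
We take~\eqref{eq:drift} as the definition of $\Gamma$ at every state, even when a mass exceeds $1$. It is linear in $\zeta$ and affine in the pair $(x,y)$. Minimizing its maximum over $(x,y)$ is therefore a linear program.

\medskip\noindent\textbf{The two phases:} The process has a second parameter $s\in[0,1]$, and we write $\omega=(\lambda,s)$. In the first phase, $k<N$, the forecasts are $F=G=0$ and the speeds of the clocks are prescribed. Let $e_k(s)$ be the projection of $N(2s-1)$ onto $[-k,k]$, and set
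\[
\alpha_k(s)=\frac{1-e_{k+1}(s)+e_k(s)}{2},\qquad Z_k(s)=\{\zeta\in Z:\ \alpha=\alpha_k(s)\}.
\]
One player thus moves alone for a while, and then both move at the same speed until $(a,b)=(\rho s,\rho(1-s))$. In the second phase, $k\ge N$, the speeds are free, that is $Z_k(s)=Z$, and the forecasts are
\[
F(s)=\min\Big\{M,\frac{\kappa s}{2(1-s)}\Big\},\qquad G(s)=F(1-s),
\]
with $F(1)=M$.

The constant $\frac23$ comes from the following balance. The anchor makes $D$ start at or below $-(1-\rho)^2$. In both phases the drift can be kept nonpositive, unless an improving profile appears. Switching on the reserve between the phases costs at most $\kappa\rho^2/4$. Finally, $(1-\rho)^2=\rho^2/4$ at $\rho=\frac23$. Free speeds are what allows us to work with a bound on the \emph{product} of the payoffs: such a bound keeps only one of the two weighted payoffs below its forecast, and the linear program can advance the corresponding clock.

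\medskip\noindent\textbf{Tuning:} Two conditions remain. The clocks must run out together, and the bound on $\lambda\phi_1+(1-\lambda)\phi_2$ must control both players. We obtain them from the two parameters by a fixed point argument, which requires the process to be continuous in $\omega$. To this end, we solve the linear programs only on the grids
\[
\G_k=\{0,1/K_k,\dots,1\}^2,\qquad K_k=2N\cdot2^k,
\]
and interpolate in between. The resulting procedure is Algorithm~\ref{alg}. The rounding and the change of anchor are specified in Appendix~\ref{app:tuning}.

\begin{algorithm}[ht]
\caption{Fictitious Play with Two Clocks}\label{alg}
\KwIn{a nonnegative bilinear game, an integer $N\ge3$ and an anchor $(x^\circ,y^\circ)$}
rescale $R$ and $C$, \textbf{check} that $x^\circ$ and $y^\circ$ are tame, and set $z_0\equiv(1-\rho)(x^\circ,y^\circ)$\;
\For{$k=0,\dots,2N-1$}{
  \For{$\omega=(\lambda,s)\in\G_k$}{
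    solve $\min_{\zeta\in Z_k(s)}\max_{(x,y)\in\X\times\Y}\Gamma(\zeta;x,y)$ at the state $z_k(\omega)$\;
    \textbf{check} that the value is at most $0$\;
    round a minimizer to $\zeta_k(\omega)\in Z_k(s)$ and \textbf{check} that both components are tame\;
  }
  extend $\zeta_k$ to $[0,1]^2$ by bilinear interpolation and set $z_{k+1}=z_k+\tau\zeta_k$\;
}
\Return{the profile $(\bx/\mu(\bx),\by/\mu(\by))$ with the best ratio, over $(\bx,\by)\in z_{2N}(\G_{2N})$}\;
\BlankLine
\emph{If a check fails, replace the anchor as in Property~\ref{prop:restart} and go back to line 1.}
\end{algorithm}

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given a nonnegative bilinear game and a rational $\delta\in(0,\frac23)$, computes a $(\frac23-\delta)$-relative equilibrium in time $2^{O(1/\delta)}\poly(L)$.
\end{theorem}

The drift is analyzed in Appendix~\ref{app:drift}, and the proof is completed in Appendix~\ref{app:tuning}. The theorem covers bimatrix games with nonnegative entries. It also covers two-player extensive form games with perfect recall and nonnegative payoffs at the leaves, in time polynomial in the size of the tree. There the guarantee is ex ante and holds against every deviation.

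\section{Related Work}

\noindent\textbf{Relative equilibria:} The closest results are those of~\cite{FNS,Das,Rub18,BPR} recalled in the introduction. Putting mass on a largest entry already appears in the $\frac12$-approximation of~\cite{FNS}. The sampling method is due to Alth\"ofer~\cite{Alt} and to Lipton, Markakis and Mehta~\cite{LMM}. H\'emon, de~Rougemont and Santha~\cite{HRS} gave a multiplicative version whose support size depends on a lower bound for the equilibrium payoffs. Theorem~\ref{thm:support} removes this dependence by passing to a perturbed game in the sense of Selten~\cite{Sel}.

\medskip\noindent\textbf{Additive equilibria:} Tsaknakis and Spirakis~\cite{TS} introduced descent on the exploitability with directions found by linear programming. Their method was refined to the errors $\frac13+\delta$~\cite{DFM} and about $0.30954+\delta$~\cite{LiLi}. For symmetric games, Soleymani, Jaillet and Farina~\cite{SJF} reach $1-1/\sqrt2+\delta$ by averaging the solutions of successive zero-sum games and telescoping the errors. Our process is close to theirs in this respect. These analyses use an upper bound on the payoffs and do not give a relative guarantee. Conversely, the additive error $\frac13+\delta$ implied by Theorem~\ref{thm:main} does not improve on them.

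\medskip\noindent\textbf{Fictitious Play and Lyapunov functions:} Averaging successive responses goes back to Brown~\cite{Bro}. Differentiating the exploitability along such a process is the method of Harris~\cite{Har} for zero-sum games and of Perrin et al.~\cite{Per} for monotone mean field games. We use the same kind of cancellation, which occurs when the increment equals the deviation, but we assume no monotonicity. Building a solution by adding mass gradually is borrowed from the continuous greedy algorithm~\cite{CCPV}.

\section{Conclusion}

With nonnegative payoffs, relative equilibria are quasi-polynomial to compute for every constant error, like additive ones, and the ratio $\frac23-\delta$ can be reached in polynomial time. We do not claim that $\frac23$ is optimal, and the exact polynomial time threshold remains open. The constants in Algorithm~\ref{alg} are large, and its exponential dependence on $1/\delta$ comes only from the search over the two parameters. A faster way to tune them, and an extension to more than two players, are natural next steps.

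\appendix

\section{Small Supports in Bimatrix Games}\label{app:support}

We use the multiplicative Chernoff bounds in the following form. Let $S$ be the average of $T$ independent copies of a $[0,1]$-valued variable with mean $\nu$, and let $\eta\in(0,1)$. Then
\begin{align*}
\mathbb P\big(S\ge(1+\eta)H\big)&\le e^{-\eta^2HT/3}&&\text{if }\nu\le H,\\
\mathbb P\big(S\le(1-\eta)H\big)&\le e^{-\eta^2HT/2}&&\text{if }\nu\ge H.
\end{align*}

\begin{proof}[Proof of Theorem~\ref{thm:support}]
If one payoff matrix is zero, any action of that player together with a pure best response is an exact equilibrium. Otherwise, rescale so that both matrices have largest entry $1$. Choose a column $j^*$ in which $R$ has an entry $1$, and a row $i^*$ in which $C$ has an entry $1$. Let $\eta=\varepsilon/4$, and let $(x',y')$ be a Nash equilibrium of the game
\[
R'_{ij}=(1-\eta)R_{ij}+\eta R_{ij^*},\qquad C'_{ij}=(1-\eta)C_{ij}+\eta C_{i^*j}.
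\]
Set $x=(1-\eta)x'+\eta\mathbf 1_{i^*}$ and $y=(1-\eta)y'+\eta\mathbf 1_{j^*}$, where $\mathbf 1_i$ denotes a pure strategy. Since $R'y'=Ry$, the strategy $x'$ is a best response to $y$ for the matrix $R$. Writing $H=h_1(y)$ and using nonnegativity, we get
\[
xRy\ge(1-\eta)H,\qquad H\ge\eta .
\]

Let $\hat x$ and $\hat y$ be the empirical distributions of $T$ samples from $x$ and $T$ samples from $y$, all independent. Note that $(1-\eta)^2\ge\frac12$. By the Chernoff bounds, each of the following statements fails with probability at most $e^{-\eta^3T/4}$:
\begin{itemize}
\item $(R\hat y)_i\le(1+\eta)H$, for any given row $i$;
\item $\hat xRy\ge(1-\eta)^2H$;
\item $\hat xR\hat y\ge(1-\eta)^3H$, conditionally on any $\hat x$ that satisfies the previous statement.
\end{itemize}
The same holds for the second player. This makes $m+n+4$ statements, and $e^{-\eta^3T/4}\le1/(m+n+5)$. Hence all of them hold for some outcome. For this outcome,
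\[
\hat xR\hat y\ge\frac{(1-\eta)^3}{1+\eta}\,h_1(\hat y)\ge(1-\eta)^4h_1(\hat y)\ge(1-\varepsilon)\,h_1(\hat y),
\]
and likewise for $C$. The algorithm tests all pairs of multisets of size $T$.
\end{proof}

\section{Fictitious Play with Two Clocks: the Drift}\label{app:drift}

In this section, we show that $\Gamma$ controls the variation of $D+W$, and that a positive value in Algorithm~\ref{alg} always reveals an improving profile.

\begin{property}\label{prop:step}
Fix $\lambda$, $F$ and $G$. Let $\zeta=(u,v)\in Z$ have tame components, and suppose that both masses of $z'=z+\tau\zeta$ are at most $1$. Then, for all $(x,y)\in\X\times\Y$,
\[
D(z';x,y)+W(z')\le D(z;x,y)+W(z)+\tau\,\Gamma(\zeta;x,y)+\tfrac12M\tau^2 .
\]
\end{property}

\begin{proof}
The clocks of $z'$ are $a-\tau\alpha$ and $b-\tau\beta$, so $D+W$ evaluated at $z'$ is a quadratic polynomial in $\tau$. The coefficients of $\tau$ in the two brackets of $D$ and in $W$ are, respectively,
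\begin{gather*}
(\alpha x-u)R\by+\bx R(\beta y-v)+(\rho-a)\,xRv-b\,uRy,\\
(\alpha x-u)C\by+\bx C(\beta y-v)+(\rho-b)\,uCy-a\,xCv,\\
F[\alpha b-\beta(\rho-a)]+G[\beta a-\alpha(\rho-b)].
\end{gather*}
With the weights $\lambda$, $1-\lambda$ and $1$, they add up to~\eqref{eq:drift}. The coefficient of $\tau^2$ is
\[
\alpha\,xAv+\beta\,uAy-uAv-\alpha\beta(F+G)\le2\alpha\beta M\le M/2,
\]
by tameness and nonnegativity.
\end{proof}

The next two properties rest on one identity. For a pair $(x,y)$, write $f=\lambda\,xRy$ and $g=(1-\lambda)\,xCy$. If the increment copies the deviations, that is $\zeta=(\alpha x,\beta y)$, the first line of~\eqref{eq:drift} vanishes and
\begin{equation}\label{eq:copy}
\Gamma\big((\alpha x,\beta y);x,y\big)=(f-F)\big[\beta(\rho-a)-\alpha b\big]+(g-G)\big[\alpha(\rho-b)-\beta a\big].
\end{equation}

\begin{property}\label{prop:first}
For every $\omega\in[0,1]^2$ and $k\le N$, the clocks of $z_k(\omega)$ are
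\begin{equation}\label{eq:clocks}
a=\rho-\tfrac\tau2\big(k-e_k(s)\big),\qquad b=\rho-\tfrac\tau2\big(k+e_k(s)\big).
\end{equation}
In particular, $(a,b)=(\rho s,\rho(1-s))$ for $k=N$. Moreover, the linear programs of the first phase have value at most $0$.
\end{property}

\begin{proof}
The function $\alpha_k$ is affine between consecutive multiples of $1/(2N)$, and $2N$ divides $K_k$. Bilinear interpolation therefore reproduces it, so the first component of $\zeta_k(\omega)$ has mass $\alpha_k(s)$ for every $\omega$. Summing these masses gives~\eqref{eq:clocks}, whose right-hand sides lie in $[0,\rho]$.

Now let $k<N$ and $\alpha=\alpha_k(s)$. We claim that both brackets in~\eqref{eq:copy} are nonpositive. By symmetry, assume $s\ge\frac12$, so that $e_{k+1}\ge e_k\ge0$ and $\alpha\le\beta$.
\begin{itemize}
\item If $e_k=k$, then $a=\rho$. The brackets are $-\alpha b\le0$ and $\alpha(\rho-b)-\beta\rho\le0$.
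\item If $e_k<k$, then $e_{k+1}=e_k$ and $\alpha=\beta=\frac12$. Both brackets equal $(\rho-a-b)/2$, which is nonpositive because $a+b=2\rho-k\tau\ge\rho$.
\end{itemize}
Since $F=G=0$ and $f,g\ge0$, every pair $(x,y)$ admits an increment in $Z_k(s)$ with nonpositive drift. The minimax theorem concludes.
\end{proof}

\begin{property}\label{prop:second}
If a linear program of the second phase has positive value, then any optimal strategy $(x,y)$ of the maximizer is an improving profile.
\end{property}

\begin{proof}
We have $a+b=\rho$ at step $N$, and the clocks never increase. Hence $a,b\ge0$ and $a+b\le\rho$. By the minimax theorem, $\Gamma(\zeta;x,y)>0$ for all $\zeta\in Z$. Applying~\eqref{eq:copy} to $\zeta=(x,0)$ and to $\zeta=(0,y)$ gives
\begin{align*}
c_1&:=(\rho-b)(g-G)-b(f-F)>0,\\
c_2&:=(\rho-a)(f-F)-a(g-G)>0 .
\end{align*}
Their sum is $(\rho-a-b)(f-F+g-G)$, so $a+b<\rho$. In particular, $\rho-a$ and $\rho-b$ are positive. The identities
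\begin{align*}
a\,c_1+(\rho-b)\,c_2&=\rho(\rho-a-b)(f-F),\\
(\rho-a)\,c_1+b\,c_2&=\rho(\rho-a-b)(g-G)
\end{align*}
then show that $f>F$ and $g>G$. If $F=M$ or $G=M$, one of the payoffs at $(x,y)$ exceeds $M$. Otherwise $FG=\kappa^2/4$, and
\[
(xRy)(xCy)\ge4\lambda(1-\lambda)(xRy)(xCy)=4fg>\kappa^2 .\qedhere
\]
\end{proof}

\section{Fictitious Play with Two Clocks: Tuning and Running Time}\label{app:tuning}

In this section, $O(\cdot)$ hides only absolute constants. For $w\in\mathbb R^m$, define the seminorm
\[
\|w\|=\max\Big\{|\mu(w)|,\ \tfrac1M\max_{y\in\Y}|wRy|,\ \tfrac1M\max_{y\in\Y}|wCy|\Big\}.
\]
We define $\|w\|$ symmetrically for $w\in\mathbb R^n$, and set $\|(u,v)\|=\|u\|+\|v\|$. A partial strategy is tame exactly when its seminorm equals its mass. Nonnegative combinations of tame partial strategies are tame.

\medskip\noindent\textbf{First anchor:} We compute vertices spanning the affine hulls of $\X$ and $\Y$, and let $x^\circ$ and $y^\circ$ be their barycenters. If $x^\circ Ry^\circ=0$, then by nonnegativity the first payoff vanishes on all pairs of these vertices, and hence on $\X\times\Y$. In that case any $x$, together with a best response to it, is an exact equilibrium. The same applies to $C$. Otherwise $(x^\circ,y^\circ)$ is an anchor whose payoffs, before rescaling, are at least $2^{-\poly(L)}$.

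\medskip\noindent\textbf{Rounding:} Any point of $\X$ or $\Y$ can be replaced by a point of the same polytope within $\ell_1$ distance $\eta$, whose encoding length is $\poly(L,\log(1/\eta))$. To do so, we write it as a convex combination of few vertices and round the weights. All payoffs of the input game are at most $2^{\poly(L)}$, and the product of the anchor payoffs will only increase. So the rescaling factors stay between $2^{-\poly(L)}$ and $2^{\poly(L)}$, and a precision $\eta=2^{-\poly(L)}/N$ makes all the errors below at most $1/N$.

In line~6 of Algorithm~\ref{alg}, we write the minimizer as $(\alpha x,\beta y)$ and round $x$ and $y$. In the second phase we also round $\alpha$, keeping $\beta=1-\alpha$. The result lies in $Z_k(s)$, has encoding length $\poly(L,N)$, and is within $1/N$ of the minimizer in the seminorm.

\begin{property}\label{prop:restart}
When a check fails, one can compute an anchor of encoding length $\poly(L,\log N)$ whose product of payoffs is at least $\kappa$ times the current one. Hence there are at most $N\poly(L)$ restarts.
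\end{property}

\begin{proof}
A failed check yields an improving profile $(x,y)$, by the definition of tameness or by Properties~\ref{prop:first} and~\ref{prop:second}. If one of its payoffs exceeds $M$, replace it by the midpoint $\big(\frac{x+x^\circ}2,\frac{y+y^\circ}2\big)$. By nonnegativity, one payoff is then at least $(1+M)/4$ and the other is at least $1/4$. Their product is at least $33/16>\kappa^2$.

In all cases we have a profile with product larger than $\kappa^2\ge\kappa+1/N$, and rounding keeps the product at least $\kappa$. Before rescaling, the product stays between $2^{-\poly(L)}$ and $2^{\poly(L)}$, which bounds the number of restarts.
\end{proof}

From now on, we consider the last run, in which no check fails. All its states and increments are tame, and all its states have total mass at most $2$.

\begin{property}\label{prop:interp}
The maps $\omega\mapsto z_k(\omega)$ are continuous. If $\omega'$ is a vertex of a cell of $\G_k$ that contains $\omega$, then
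\begin{equation}\label{eq:close}
\|z_k(\omega)-z_k(\omega')\|\le4\tau .
\end{equation}
Moreover, for all $k<2N$, $\omega\in[0,1]^2$ and $(x,y)\in\X\times\Y$, the drift at the parameter $\omega$ and the state $z_k(\omega)$ satisfies
\[
\Gamma(\zeta_k(\omega);x,y)\le O(1/N).
\]
\end{property}

\begin{proof}
Continuity holds by construction. Two tame increments differ by at most $2$ in the seminorm, so $\zeta_j$ is $4K_j$-Lipschitz for the sup norm on $[0,1]^2$. Hence $z_k$ is Lipschitz with constant $4\tau\sum_{j<k}K_j\le4\tau K_k$, which gives~\eqref{eq:close}.

We now use two estimates that can be read from~\eqref{eq:drift}, for fixed $(x,y)$.
\begin{itemize}
\item At any state of the run, the linear form $\Gamma(\cdot\,;x,y)$ satisfies $|\Gamma(\zeta;x,y)|=O(\|\zeta\|)$ for every vector $\zeta$. Indeed, each term is a bounded scalar times one of $\alpha$, $\beta$, or a payoff of $u$ or $v$ against a partial strategy of mass at most $2$. The scalars $xA\by$ and $\bx Ay$ are bounded because the state is tame.
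\item For a fixed tame $\zeta\in Z$, the drift is $O(1)$-Lipschitz in the parameter and in the state, over the states of the run. Indeed, $a$ and $b$ are $1$-Lipschitz in the state. The first line of~\eqref{eq:drift} changes by at most $2M$ times the seminorm of the change of state. All payoffs that appear in~\eqref{eq:drift} are at most $2M$. Finally, $F$ and $G$ are at most $M$ and are $(1+2M)^2$-Lipschitz in $s$.
\end{itemize}
Let $\omega'$ be a vertex of the cell of $\omega$ in $\G_k$. The linear program at $\omega'$ has nonpositive value. By the first estimate, the rounded increment $\zeta_k(\omega')$ has drift at most $O(1/N)$ at $(\omega',z_k(\omega'))$. By the second estimate, together with~\eqref{eq:close} and $|\omega-\omega'|_\infty\le1/(2N)$, the same increment has drift at most $O(1/N)$ at $(\omega,z_k(\omega))$. Since $\Gamma$ is linear in $\zeta$, this bound passes to $\zeta_k(\omega)$, which is a convex combination of four such increments.
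\end{proof}

\begin{property}\label{prop:fixed}
There is $\omega^*=(\lambda^*,s^*)\in[0,1]^2$ such that both masses of $z_{2N}(\omega^*)$ equal $1$ and, at this profile,
\[
\max\{\phi_1,\phi_2\}=\lambda^*\phi_1+(1-\lambda^*)\phi_2 .
\]
\end{property}

\begin{proof}
Evaluate $\phi_1$, $\phi_2$ and $d=\mu(\bx)-1$ at $z_{2N}(\omega)$. These are continuous functions of $\omega$. Let $\Pi$ be the projection onto $[0,1]$. By Brouwer's theorem, the map
\[
(\lambda,s)\mapsto\big(\Pi(\lambda+\phi_1-\phi_2),\ \Pi(s+d)\big)
\]
has a fixed point $(\lambda^*,s^*)$. There, $\phi_1>\phi_2$ forces $\lambda^*=1$, and $\phi_1<\phi_2$ forces $\lambda^*=0$. This proves the displayed equality.

Similarly, $d>0$ forces $s^*=1$. But for $s=1$, Property~\ref{prop:first} shows that $\mu(\by)=1$ at step $N$. Masses never decrease and add up to $2$ at the end, so $d\le0$, a contradiction. In the same way, $d<0$ forces $s^*=0$, in which case $\mu(\bx)=1$ at step $N$ and $d\ge0$. Therefore $d=0$, and both masses equal $1$.
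\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We follow the trajectory $z_k=z_k(\omega^*)$. Its masses are nondecreasing and end at $1$, so Property~\ref{prop:step} applies at every step. By Property~\ref{prop:interp}, each step increases $D+W$ by at most $O(1/N^2)$, where $W$ is taken with the forecasts of the current phase.

Fix $(x,y)\in\X\times\Y$. At the start, $a=b=\rho$ and $\bx R\by=\bx C\by=(1-\rho)^2=\frac19$. Nonnegativity gives $D(z_0;x,y)\le-\frac19$. Since $W=0$ in the first phase,
\[
D(z_N;x,y)\le-\tfrac19+O(1/N).
\]
At step $N$, the clocks are $(\rho s^*,\rho(1-s^*))$. The reserve of the second phase therefore starts at
\[
W(z_N)=\rho^2\big[F(s^*)(1-s^*)^2+G(s^*)(s^*)^2\big]\le\kappa\rho^2s^*(1-s^*)\le\frac\kappa9 .
\]
It vanishes at $z_{2N}$, where $a=b=0$. Summing over the second phase, we obtain
\[
D(z_{2N};x,y)\le D(z_N;x,y)+W(z_N)+O(1/N)\le\frac{\kappa-1}9+O(1/N)=O(1/N).
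\]
We now take for $x$ and $y$ best responses to the components of $z_{2N}$. By Property~\ref{prop:fixed}, $\max\{\phi_1,\phi_2\}\le O(1/N)$ at the profile $z_{2N}$. Both payoffs at this profile are at least $\frac19$, because it is the sum of $z_0$ and of partial strategies.

Let $\omega'$ be a vertex of the cell of $\omega^*$ in $\G_{2N}$, and let $(x',y')$ be the normalization of $z_{2N}(\omega')$. By~\eqref{eq:close} and tameness, $(x',y')$ is within $8\tau$ of $z_{2N}(\omega^*)$ in the seminorm. Its payoffs and best response payoffs thus differ from those at $\omega^*$ by $O(1/N)$. For $N$ larger than an absolute constant, we get $x'Ry'\ge\frac1{10}$ and
\[
\rho\,h_1(y')\le x'Ry'+O(1/N)\le\big(1+O(1/N)\big)\,x'Ry',
\]
and likewise for the second player. So $(x',y')$ is a $(\frac23-O(1/N))$-relative equilibrium, and the output of the algorithm is at least as good. It suffices to take $N=\lceil c/\delta\rceil$ for a large enough absolute constant $c$.

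It remains to bound the running time. One run visits $\sum_{k\le2N}(K_k+1)^2=2^{O(N)}$ grid points and solves a constant number of linear programs at each of them. Each state that it evaluates is a combination of $z_0$ and of at most $8N$ rounded increments, with coefficients of encoding length $O(N)$. Every linear program therefore has size $\poly(L,N)$. By Property~\ref{prop:restart}, there are at most $N\poly(L)$ runs, and the total time is $2^{O(1/\delta)}\poly(L)$.
\end{proof}

\end{document}
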